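\documentclass[12pt]{article}
\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Distinct Partial Sums in Abelian Groups: Alspach's Conjecture for Large Sets and the Number of Sequencings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a set of $k$ nonzero elements of an abelian group. A {\em sequencing} of $A$ is an ordering whose partial sums $s_0=0,s_1,\ldots,s_k$ are distinct, except that $s_k$ may equal $s_0$. Alspach conjectured that every such subset of a cyclic group with nonzero sum has a sequencing. We prove this, in every abelian group, for all $k$ beyond an absolute constant. Alspach's Conjecture therefore holds in full for all but finitely many primes. We also determine the number of sequencings of every set $A$ up to a factor $e^{o(k)}$. There are always at least $k!\,e^{-k-o(k)}$, which is best possible, and in $\Z_p$ there are $k!\,e^{o(k)}\prod_{i<k}(1-i/p)$, whatever the structure of $A$.
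\end{abstract}

\section{Introduction}\label{sec:intro}

We study the ways in which a finite subset of a group can be ordered so that its partial sums do not repeat. Let $(G,+)$ be an abelian group and let $A\subseteq G\setminus\{0\}$ have $k$ elements, with sum $s$. The {\em partial sums} of an ordering $(a_1,\ldots,a_k)$ of $A$ are $s_i=a_1+\cdots+a_i$ for $0\le i\le k$. The ordering is a {\em sequencing} if $s_i\ne s_j$ whenever $0\le i<j\le k$ and $(i,j)\neq(0,k)$. We write $N(A)$ for the number of sequencings of $A$.

\begin{conj}\label{conj:alspach}{\rm (Alspach, see \cite{BH05})}
Every subset of $\Z_n\setminus\{0\}$ with nonzero sum has a sequencing.
\end{conj}

A weaker conjecture disregards $s_0$. For prime $n$ it goes back to Graham.

\begin{conj}\label{conj:adms}{\rm (Archdeacon, Dinitz, Mattern and Stinson \cite{ADMS16})}
Every subset of $\Z_n\setminus\{0\}$ has an ordering in which $s_1,\ldots,s_k$ are distinct.
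\end{conj}

Bode and Harborth \cite{BH05} proved Conjecture~\ref{conj:alspach} for $k\ge n-2$. Hicks, Ollis and Schmitt \cite{HOS19} proved it for prime $n$ when $k\le10$ or $k=n-3$. Costa, Della Fiore, Fontana and Vena \cite{CDFV26} have since found sequencings in all abelian groups for $k\le20$.

For Conjecture~\ref{conj:adms} much more is known. Small subsets of $\Z_p$ were treated by Kravitz \cite{K24}, Sawin \cite{S15}, and Bedert and Kravitz \cite{BK24}. Large subsets were treated by M\"uyesser and Pokrovskiy \cite{MP25} and by Bedert, Buci\'c, Kravitz, Montgomery and M\"uyesser \cite{BBKMM25}. Pham and Sauermann \cite{PS26} covered the range in between, which settled Graham's case for large primes. Following work of Costa, Della Fiore, Feng and Liu \cite{CDFL26} on composite orders, Kuang and Wang \cite{KW26a} and Nguyen, Tran and Vu \cite{NTV26} proved the conjecture for all sufficiently large $k$ in all finite abelian groups. Kuang and Wang \cite{KW26b} then extended this to all finite groups.

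The main theorems of \cite{KW26a,KW26b,NTV26} allow one of $s_1,\ldots,s_{k-1}$ to be zero. They yield a sequencing if $s=0$, and also if $-s\notin A$ (adjoin $-s$ to $A$), but this reduction fails when $-s\in A$. Kuang and Wang \cite{KW26a} do obtain a sequencing whenever $A$ has a dissociated subset of size $C(\log k)^2/\log\log k$. We remove these hypotheses, and in place of one ordering we find the largest number that can be guaranteed, up to a factor $e^{o(k)}$.

\begin{thm}\label{th:main}
There are absolute constants $k_0$ and $c>0$ such that every set $A$ of $k\ge k_0$ nonzero elements of an abelian group satisfies
$$N(A)\ge k!\,\exp(-k-k^{1-c}).$$
In particular, Alspach's Conjecture holds for every $n$ when $k\ge k_0$.
\end{thm}

\begin{cor}\label{cor:primes}
Alspach's Conjecture holds for all $k$ when the least prime factor of $n$ is sufficiently large, and so for all but finitely many primes $n$.
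\end{cor}

In fact we find the exponential rate of $N(A)$ for every set $A$. For $0\le x\le1$ put
$$\varphi(x)=-\int_0^1\log(1-xt)\,dt=\sum_{i\ge1}\frac{x^i}{i(i+1)}.$$
This function is increasing, with $\varphi(x)\le x$, $\varphi(1)=1$ and $|\varphi(x)-\varphi(y)|=O(|x-y|^{1/2})$. Comparing a sum with an integral gives, for $1\le k\le\nu$,
\begin{equation}\label{eq:birthday}
e^{-k\varphi(k/\nu)}\le\prod_{i=0}^{k-1}(1-i/\nu)\le ek\cdot e^{-k\varphi(k/\nu)}.
\end{equation}
The product is the probability that $k$ independent uniform samples from a set of size $\nu$ are distinct. The relevant $\nu$ measures the room available to the partial sums. For a subgroup $H$, let $m_H(A)$ be the largest number of cosets of $H$ met by the partial sums of a single ordering of $A$. Define
$$\nu(A)=\min\big\{m_H(A)\,|H| \;:\; H \text{ a finite subgroup with } |A\setminus H|\le k/(\log k)^2\big\},$$
with $\nu(A)=\infty$ if there is no such $H$. Note that $m_H(A)|H|\ge k$ whenever $|A\setminus H|\le k/2$, since either $A\subseteq H$ or $m_H(A)\ge2$.

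\begin{thm}\label{th:count}
Every set $A$ of $k\ge k_0$ nonzero elements of an abelian group satisfies
$$N(A)=k!\,\exp\big(-k\,\varphi(k/\nu(A))+O(k/\log k)\big).$$
If the group is $\Z_p$ with $p$ prime, then $\nu(A)=p$ and the error term is $O(k^{1-c})$.
\end{thm}

Taking $A=\Z_{k+1}\setminus\{0\}$ shows that the term $-k$ in Theorem~\ref{th:main} cannot be improved. We know of no earlier estimate of this precision for general sets. We do not prove Alspach's Conjecture for $20<k<k_0$.

The paper is arranged as follows. In Section~\ref{sec:prob} we repair a random ordering when the partial sums spread out quickly. In Section~\ref{sec:sub} we show that otherwise $A$ is concentrated in a small subgroup, and in Section~\ref{sec:constr} we construct many sequencings in that case. In Section~\ref{sec:count} we prove the matching upper bound and deduce the results above. This division into cases parallels \cite{KW26a,KW26b,NTV26}, but we use none of the earlier theorems on partial sums. Throughout, $k$ is sufficiently large unless we say otherwise, and implied constants are absolute unless a subscript shows a dependence. We use the inequalities of Azuma, Hoeffding and McDiarmid in their standard forms.

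\section{The probabilistic approach}\label{sec:prob}

In this section and the next, $G$ is finite and $\eps=k^{-10^{-6}}$. For a character $\chi$ of $G$ let
$$\lambda(\chi)=\frac1k\sum_{a\in A}(1-\re\chi(a))=\frac1{2k}\sum_{a\in A}|1-\chi(a)|^2,$$
and let $\Gamma_0=\{\chi:\lambda(\chi)\le\eps^{120}\}$. Call $A$ {\em scattered} if $|\Gamma_0|\le\eps|G|/k$.

We show that a constant proportion of the orderings of a scattered set are close to sequencings. The idea of locally repairing a random ordering is due to Pham and Sauermann \cite{PS26}. We use a different repair, which can be made in a single pass and is easy to reverse.

\begin{lem}\label{lem:visits}
Let $A$ be scattered, let $t$ be a fixed positive integer and let $B\subseteq G$ with $|B|\le2k$. Let $M$ be the number of indices $i$ with $s_i\in B$ in a uniformly random ordering of $A$. Then $\E M^t=O_t((\eps k)^t)$.
\end{lem}

\begin{proof}
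Give the elements of $A$ independent uniform labels in $[0,1]$ and order them by label. Let $S(\tau)$ be the sum of the elements with label at most $\tau$, and let $T$ be the measure of $\{\tau\in[0,1]:S(\tau)\in B\}$. The $k+1$ spacings determined by the labels are independent of the ordering, and each has mean $1/(k+1)$. So the expectation of $T$ given the ordering is $M/(k+1)$, and Jensen's inequality gives $\E M^t\le(k+1)^t\,\E T^t$.

Call $(\tau_1,\ldots,\tau_t)$ {\em separated} if these points cut $[0,1]$ into $t+1$ intervals, each of length at least $\eps$. Fix a separated tuple. Let $p_1,\ldots,p_t$ be the lengths of the first $t$ intervals and let $p_0$ be that of the last. Prescribing $S(\tau_1),\ldots,S(\tau_t)$ prescribes the sum of the elements in each of the first $t$ intervals. By Fourier inversion, this event has probability at most
$$\frac1{|G|^t}\sum_{\chi_1,\ldots,\chi_t}\ \prod_{a\in A}\Big|p_0+\sum_{u=1}^tp_u\chi_u(a)\Big|.$$
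Since $|p_0+\sum_up_u\chi_u(a)|^2\le1-2p_0\sum_up_u(1-\re\chi_u(a))$, this is at most
$$\Big(\frac1{|G|}\sum_\chi e^{-\eps^2k\lambda(\chi)}\Big)^t\le\Big(\frac\eps k+e^{-\eps^{122}k}\Big)^t\le\Big(\frac{2\eps}k\Big)^t.$$
Hence all of the $S(\tau_u)$ lie in $B$ with probability at most $(4\eps)^t$. On the other hand, the separated tuples with this property have measure at least $\max(T-2t\eps,0)^t$. Thus $\E\max(T-2t\eps,0)^t\le(4\eps)^t$, and so $\E T^t=O_t(\eps^t)$.
\end{proof}

Short zero-sum blocks are handled by the Local Lemma, as in \cite{KW26b}. We use the following form, which follows from Lu and Sz\'ekely \cite{LS07}. Consider events that each prescribe the entries of a uniformly random ordering in some set of positions. Suppose that, for each event, the events sharing a position or a prescribed entry with it (itself included) have total probability at most $1/8$. Then the probability that no event occurs is at least $e^{-4\Sigma}$, where $\Sigma$ is the sum of the probabilities of all the events.

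\begin{lem}\label{lem:short}
Fix $r$. With probability at least $e^{-8r}$, a uniformly random ordering of $A$ has no nonempty block of fewer than $r$ consecutive terms with sum zero.
\end{lem}

\begin{proof}
Take one event for each zero-sum assignment to a block of $\ell$ consecutive positions, $2\le\ell<r$. Any $\ell-1$ entries of such an assignment determine the last. So the events on a given block have total probability at most $2/k$, and those among them with a given entry in a given position have total probability at most $2/k^2$. The events involving a given position, or a given entry, therefore have total probability at most $2r^2/k$. Also $\Sigma\le2r$, and the Local Lemma applies.
\end{proof}

\begin{thm}\label{th:scattered}
If $A$ is scattered then $N(A)\ge k!\,\exp(-\eps^{1/5}k)$.
\end{thm}

\begin{proof}
Let $r=5\cdot10^6$, so that $\eps^{r/2}=k^{-5/2}$. Let $(x_1,\ldots,x_k)$ be a uniformly random ordering, with subscripts read modulo $k$. For each index $\ell$, let $F_\ell$ be the set of all elements
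$$\kappa-\sum_{u\in[i,i'-1]\setminus\{q\}}x_u,$$
where $\kappa\in\{0,s\}$ and the integers $i,i',q$ satisfy
\begin{equation}\label{eq:range}
\ell-r<i'\le\ell,\qquad i'-k/2\le i\le q<\min(i+r,i').
\end{equation}
Call $\ell$ {\em bad} if $x_\ell\in F_\ell$, and {\em good} otherwise.

Once $i'$, $q-i$ and the residue of $i$ modulo $r$ are fixed, the sets $[i,i'-1]\setminus\{q\}$ form a chain. The corresponding sums are then among the partial sums of a uniformly random ordering. There are at most $r^3$ such chains. Lemma~\ref{lem:visits}, with $t=r$ and $B=(-A)\cup(s-A)$, and Markov's inequality show that $|F_\ell\cap A|\le\eps^{1/2}k$ except with probability $O(k^{-5/2})$.

The set $F_\ell$ depends only on the $\lfloor k/2\rfloor+r$ entries that cyclically precede $x_\ell$. Reveal the entries in cyclic order, starting with the first of these. Each of $x_\ell,\ldots,x_{\ell+r-1}$ is then uniform on at least $k/3$ elements when its turn comes. So $\ell$ is bad with probability $O(\eps^{1/2})$, and $\ell,\ldots,\ell+r-1$ are all bad with probability at most $(3\eps^{1/2})^r+O(k^{-5/2})=O(k^{-5/2})$. Together with Lemma~\ref{lem:short}, this shows that at least $e^{-8r}k!/2$ orderings have all of the following properties:
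\begin{itemize}
\item no nonempty block of fewer than $r$ consecutive terms has sum zero;
\item no $r$ consecutive indices are bad, and $k-1$ and $k$ are good;
\item at most $\eps^{1/4}k$ indices are bad.
\end{itemize}

Take such an ordering. Cut it after each good index, and move the last term of each piece to the front of that piece. For $1\le i\le k$ let $g(i)$ be the least good index that is at least $i$, so that $g(i)<i+r$. The $i$th partial sum of the new ordering is
$$t_i=x_1+\cdots+x_{i-1}+x_{g(i)}.$$

Let $1\le i<i'\le k$. If $g(i)=g(i')$, then $t_{i'}-t_i=x_i+\cdots+x_{i'-1}$ has fewer than $r$ terms and is nonzero. Otherwise $g(i)<i'$, and
$$t_{i'}-t_i=x_{g(i')}+\sum_{u\in[i,i'-1]\setminus\{g(i)\}}x_u,\qquad
s-(t_{i'}-t_i)=x_{k+g(i)}+\sum_{u\in[i',k+i-1]\setminus\{g(i')\}}x_u.$$
One of the two intervals has length at most $k/2$ and so satisfies (\ref{eq:range}), with $\ell=g(i')$ or $\ell=k+g(i)$ respectively. As $\ell$ is good, that expression is neither $0$ nor $s$. In either case $t_{i'}-t_i\notin\{0,s\}$. Thus $t_1,\ldots,t_k$ are distinct. For $i<k$ we have $g(i)<k=g(k)$, so $t_k-t_i\ne s$, which says that $t_i\ne0$. The new ordering is a sequencing.

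The old ordering is determined by the new one and the set of bad indices. There are at most $(k+1)^{\eps^{1/4}k}$ possibilities for that set, and the result follows.
\end{proof}

\section{Sets concentrated in a subgroup}\label{sec:sub}

Kneser's Theorem \cite{K53} says that if $Q$ is a nonempty subset of a finite abelian group and $S$ is the stabilizer of the $j$-fold sumset $jQ$, then $|jQ|\ge j|Q+S|-(j-1)|S|$.

\begin{lem}\label{lem:kneser}
If $0\in Q$, then either $jQ=\langle Q\rangle$ or $|jQ|\ge j|Q|/2$.
\end{lem}

\begin{proof}
We have $S\subseteq jQ$. If $Q\subseteq S$, then $jQ=\langle Q\rangle$. Otherwise $|Q+S|\ge2|S|$, and Kneser's Theorem gives $|jQ|\ge j|Q+S|/2$.
\end{proof}

Let $H$ be a subgroup of order $n$. A {\em $g$-pair} is a set of two distinct elements of $A\cap H$ with sum $g$. Different $g$-pairs are disjoint. Call $g$ {\em popular} if there are at least $\eps^{120}n$ such pairs. The construction in Section~\ref{sec:constr} needs two properties of $H$ and $\eps$.
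\begin{itemize}
\item[(H1)] $k\ge\eps n$ and $|A\setminus H|\le\eps^{110}n$.
\item[(H2)] $H$ has a subgroup $K$ of index at most $2$, each nonzero element of which is a sum of at most $\eps^{-2}$ popular elements. If $K\ne H$, then $|A\cap(H\setminus K)|\ge k/2$.
\end{itemize}

\begin{thm}\label{th:structure}
If $A$ is not scattered, then some subgroup $H$ satisfies {\rm (H1)} and {\rm (H2)}.
\end{thm}

\begin{proof}
The triangle inequality gives $\lambda(\chi\psi)^{1/2}\le\lambda(\chi)^{1/2}+\lambda(\psi)^{1/2}$. So, with $j=\lceil9/\eps\rceil$, every product of $j$ members of $\Gamma_0$ has $\lambda\le100\eps^{118}$. By Parseval's identity, at most $4|G|/k$ characters have $\lambda\le1/2$, and this is less than $j|\Gamma_0|/2$. By Lemma~\ref{lem:kneser} these products form a subgroup $\Gamma\supseteq\Gamma_0$. Let $H$ be the annihilator of $\Gamma$. Then $|H|=|G|/|\Gamma|\le k/\eps$. The average of $\lambda$ over $\Gamma$ is $|A\setminus H|/k$, so $|A\setminus H|\le100\eps^{118}k$.

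We now shrink $H$. Suppose that $n=|H|\le k/\eps$ and that $B=A\cap H$ has at least $0.9k$ elements. Let $Q$ be the set of popular elements and let $K=\langle Q\rangle$. At most $2\eps^{120}n^2+k\le3\eps^{118}k^2$ ordered pairs from $B$ have a sum outside $Q$. Hence, for some $a_0\in B$, the set $B'=\{a\in B:a_0+a\in Q\}$ omits at most $4\eps^{118}k$ elements of $B$. Now $B'\subseteq K-a_0$, and some two elements of $B'$ have a popular sum, so $2a_0\in K$. Thus $H'=K\cup(a_0+K)$ is a subgroup containing $B'$. If $H'\ne H$, replace $H$ by $H'$ and repeat.

Each replacement at least halves $|H|$, which stays above $k/2$. So there are $O(\log k)$ rounds, and throughout $|A\setminus H|=O(\eps^{118}k\log k)$. This justifies the supposition at each round and gives (H1).

At the end $H=K\cup(a_0+K)$. If $K\ne H$, then $B'\subseteq H\setminus K$. Finally, $|Q|\ge|B'|\ge k/2$, so Lemma~\ref{lem:kneser} gives $\lceil4/\eps\rceil(Q\cup\{0\})=K$. This proves (H2).
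\end{proof}

\section{The constructive approach}\label{sec:constr}

In this section $G$ need not be finite, $H$ is a subgroup of large finite order $n$, and $\eps$ is any number with
\begin{equation}\label{eq:eps}
n^{-10^{-5}}\le\eps\le n^{-10^{-12}}.
\end{equation}
We put $\eta=\eps^{1400}$ and $\delta=\eps^{30000}$, so that $\delta\ge n^{-0.3}$.

Give the arc $x\to y$ the {\em color} $y-x$. A sequencing is then a directed path from $0$ to $s$ (a cycle, if $s=0$) whose colors are the elements of $A$, each used once. A {\em linear forest} is a union of vertex-disjoint directed paths, which may be single vertices. We shall find many linear forests that use almost all of the colors, and complete each of them to a sequencing. Absorbing colors by means of $g$-pairs comes from \cite{BBKMM25}. The absorption of vertices, and the pairing of an arbitrary set with two random ones, follow the strategy of \cite{MP25}.

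We need three lemmas. The first is a form of Montgomery's robustly matchable graphs.

\begin{lem}\label{lem:template}
Let $h$ be large and $0\le z\le h$. There is a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y\cup Z$, where $|X|=3h$, $|Y|=3h-z$ and $|Z|=h$, in which $X$ has a perfect matching to $Y\cup Z'$ for every $z$-element subset $Z'$ of $Z$.
\end{lem}

\begin{proof}
Montgomery \cite[Lemma 10.7]{M19} gives a bipartite graph of maximum degree at most $100$ with classes $X$ and $Y_0\cup Z_0$, where $|X|=3h$ and $|Y_0|=|Z_0|=2h$, in which $X$ has a perfect matching to $Y_0$ together with any $h$ vertices of $Z_0$. Add $h-z$ vertices of $Z_0$ to $Y_0$ to form $Y$, let $Z$ consist of $h$ others, and delete the rest.
\end{proof}

We call this graph a {\em template}, the members of $X$ its {\em slots}, and the members of $Z$ {\em flexible}.

A {\em shift} is a map $y\mapsto\pm y+z$ on $H$. The {\em bias} of $X\subseteq H$ is the maximum of $|\sum_{x\in X}\chi(x)|$ over the nontrivial characters $\chi$ of $H$. We call $X$ {\em uniform} if its bias is at most $\delta n$. By Hoeffding's inequality, if $X$ has bias at most $\delta n/2$, then a random subset of $X$ of any given size is uniform with probability $1-o(1)$.

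\begin{lem}\label{lem:random}
Let $\mathcal S$ be a family of $n^{O(1)}$ subsets of $H$, and let $X$ contain each element of $H$ independently with probability $\rho$. With probability $1-o(1)$, the set $X$ has size $\rho n\pm n^{2/3}$, has bias at most $n^{2/3}$, and has the following property. For every $S\in\mathcal S$ and all shifts $f_1,\ldots,f_t$ with $t\le103$, at least $\rho^t|S|-n^{2/3}$ elements $y\in S$ satisfy $f_1(y),\ldots,f_t(y)\in X$.
\end{lem}

\begin{proof}
The last count has mean at least $\rho^t|S|$. There are $n^{O(1)}$ quantities to control, and each changes by $O(1)$ when one element enters or leaves $X$. By McDiarmid's inequality, each deviates from its mean by more than $n^{2/3}$ with probability $\exp(-\Omega(n^{1/3}))$.
\end{proof}

The third lemma supplies the count. Its proof is the usual analysis of a random greedy matching (compare \cite{BB19}), modified to avoid cycles.

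\begin{lem}\label{lem:forest}
Let $X,Y,C\subseteq H$ each have size $L\ge\eps^3n$, with $0\notin C$, and suppose that at least two of them are uniform. Let $F$ be a linear forest with no arc whose tail is in $X$ or whose head is in $Y$. Then there are at least
$$\Big(\frac{L^2}{e^2n}\Big)^L\exp(-O(\eta L\log n))$$
sets $M$ of $\lceil(1-\eta)L\rceil$ arcs from $X$ to $Y$, with distinct colors from $C$, such that $F\cup M$ is a linear forest.
\end{lem}

\begin{proof}
Form the tripartite hypergraph on disjoint copies of $X$, $C$ and $Y$ whose edges are the triples $(x,c,y)$ with $x+c=y$. Two vertices lie in at most one edge. Put $D=L^2/n$ and $\beta=\eta^{13}$.

The degrees $d(v)$ in one class are values of a convolution of the other two classes (up to reflection), and one of those classes is uniform. By Parseval's identity, $\sum_v(d(v)-D)^2\le\delta^2n^2L$ in each class. Since $\delta^2\le\beta^3\eps^{15}/2$, at most $\beta D/2$ vertices in each class have $|d(v)-D|>\beta D$. Delete $\lfloor\beta D/2\rfloor$ vertices from each class, including all of these. The classes now have a common size $L'\ge(1-\beta)L$, and every degree is $(1\pm2\beta)D$.

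Repeat the following step $I=\lceil(1-\eta)L\rceil$ times. Call a remaining edge {\em permitted} if its arc does not close a cycle with $F$ and the arcs already chosen. Choose a permitted edge uniformly at random and delete its three vertices. Each vertex of $X$ lies in at most one edge that is not permitted. Put
$$q_i=1-i/L',\qquad \xi_i=3\beta q_i^{-11}.$$
For $i\le I$ we have $q_i\ge\eta/2$ and $\xi_i\le\eta$. We claim that, with probability at least $1/2$, for every $i\le I$ all remaining degrees after $i$ steps are $(1\pm\xi_i)Dq_i^2$.

Suppose that this holds after $i$ steps, write $q=q_i$ and $\xi=\xi_i$, and let $v$ be a remaining vertex. There are $(1\pm\xi)L'Dq^3+O(L')$ permitted edges avoiding $v$. An edge $\{v,w,w'\}$ meets exactly $d(w)+d(w')-2$ edges that avoid $v$, and an edge avoiding $v$ meets at most three edges at $v$. So, given that $v$ survives the next step, its expected loss of degree is
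$$\frac{2(1\pm\xi)^2D^2q^4+O(L')}{(1\pm\xi)L'Dq^3+O(L')}=(1\pm4\xi)\frac{2Dq}{L'}.$$
Here we used $L'/(D^2q^4)=o(\beta)$, which follows from (\ref{eq:eps}). In the same step $Dq_i^2$ falls by $2Dq/L'-D/L'^2$, and $\xi_iDq_i^2$ rises by at least $9\xi Dq/L'$. Therefore the two sequences
$$\pm\big(d(v)-Dq_i^2\big)-\xi_iDq_i^2$$
are supermartingales, provided we freeze them just before $v$ is deleted, or as soon as the claim fails for some vertex. They start at or below $-\beta D\le-n^{0.8}$ and have increments $O(1)$. Azuma's inequality and a union bound prove the claim.

In a run for which the claim holds, there are at least $(1-2\eta)L'Dq_i^3$ choices after $i$ steps. Also $\prod_{i<I}q_i\ge L'!/L'^{L'}\ge e^{-L}$. Each such run thus has probability at most $((1-2\eta)L'D)^{-I}e^{3L}$, and each set $M$ arises from at most $I!$ runs. The number of sets is at least
$$\frac{((1-2\eta)L'D)^Ie^{-3L}}{2\,I!}\ge(D/e^2)^L\exp(-O(\eta L\log n)).\qedhere$$
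\end{proof}

We can now prove the main result of this section.

\begin{thm}\label{th:dense}
Suppose that {\rm (H1)} and {\rm (H2)} hold, and let $m=m_H(A)$. Suppose also that either $k\le(1-3\eps)mn$ (the {\em loose} case), or $A\subseteq H$ and $n-k\le\delta n/10$ (the {\em tight} case). Then
$$N(A)\ge k!\,\exp\big(-k\,\varphi(k/(mn))-O(\eps^{1/2}k)\big).$$
\end{thm}

\begin{proof}
By (H1), $\eps n\le k\le2n$. Put
$$h=\lfloor\eps^{110}n\rfloor,\qquad j=\lfloor\eps^{450}n\rfloor,\qquad\mu=\min(m,\lceil1/\eps\rceil).$$

\medskip\noindent{\em Step 1: reserving colors and vertices.}
For each popular $g'$, let $S_{g'}$ contain one element of each $g'$-pair. Let $T_z=\{y\in H:2y\ne z\}$. If $z$ is the sum of two distinct elements of $H$, then $|T_z|\ge n/2$, because $T_z$ contains those elements and its complement is empty or a coset. Let $\mathcal S$ consist of $H$, $A\cap H$, $A\cap(H\setminus K)$ and all of the sets $S_{g'}$ and $T_z$.

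Choose disjoint sets of colors $R_1,R_2\subseteq H$ by placing each element, independently, in $R_1$ with probability $\eps$ and in $R_2$ with probability $\eps^{460}$. Fix an outcome in which both sets satisfy Lemma~\ref{lem:random} for $\mathcal S$. Then $|A\cap R_1|\ge\eps^2n/3$, so by averaging there is a $g\ne0$ with at least $4h$ $g$-pairs inside $R_1$. Take $3h+j$ of these pairs, called the {\em pool}, and identify them with $Y\cup Z$ in a template with parameters $h$ and $z=h-j$. Distinguish one element of each pool pair, and let $P$ be the set of distinguished elements of the $h$ flexible pairs.

Next choose disjoint sets of vertices $W_1,W_2\subseteq H$ in the same way, with probabilities $\eps$ and $\eps^{110}$. Fix an outcome in which both satisfy Lemma~\ref{lem:random} for the family consisting of $P$ and all sets $\{y\in S:f_1(y),\ldots,f_t(y)\in R_i\}$, where $S\in\mathcal S$, $i\in\{1,2\}$ and $f_1,\ldots,f_t$ are at most $103$ shifts.

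Fix a representative of each coset of $H$, with $0$ representing $H$. Let $\widetilde W_i$ be the union of the translates of $W_i$ by these representatives. For $y\in H$ and $z\in G$, the condition $y+z\in\widetilde W_i$ says that a certain shift of $y$ lies in $W_i$. We now have the following.
\begin{itemize}
\item[(P1)] If $S\in\mathcal S$ and $|S|\ge\eps n/2$, then any $103$ or fewer conditions of the form $f(y)\in R_1$ or $f(y)\in W_1$, with $f$ a shift, hold simultaneously for at least $\eps^{105}n$ elements $y\in S$.
\item[(P2)] For any popular $g'$ and any $z_1,z_2,z_3\in G$, at least $\eps^{1371}n$ elements $a\in S_{g'}$ satisfy $a,g'-a\in R_2$ and $a+z_1,a+z_2,a+z_3\in\widetilde W_2$.
\item[(P3)] For any $z_1,z_2,z_3\in G$, at least $\eps^{441}n$ elements $a\in P$ satisfy $a+z_1,a+z_2,a+z_3\in\widetilde W_2$.
\end{itemize}

\medskip\noindent{\em Step 2: the absorbing path.}
We build a path $\Pi$ starting at $0$, in which some two-arc subpaths have fixed ends but are otherwise left undecided until Step~5. At each moment $v$ denotes the current end of $\Pi$.

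Every vertex chosen in this step lies in $\widetilde W_1\setminus\{0,s\}$. Every color chosen lies in $A\cap R_1$ and outside the pool. Both are required to be different from all earlier choices. We make $O(\eps^{110}n)$ choices in total, and in the tight case $|H\setminus A|\le\delta n$. So these requirements rule out only $O(\eps^{110}n)$ values at any one time, and (P1) shows that each choice below can be made.

(a) For each slot of the template in turn, choose a color $a$ so that $u=v+a$, the vertex $u+g$, and the vertices $u+a'$ are all admissible. Here $a'$ runs over the distinguished elements of the pool pairs adjacent to the slot. These vertices are distinct, since $g$, $a'$ and $g-a'$ are nonzero. Call the vertices $u+a'$ {\em candidates}. Add the arc $v\to u$ and continue from $u+g$. Later, any one of the adjacent pairs can be used to fill the gap, by the path $u\to u+a'\to u+g$.

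(b) This part is carried out only in the tight case. Let $Z^*$ consist of $W_2\setminus\{0,s\}$ and all of the candidates, and put
$$\omega=2j+|A\cap R_2|-1,\qquad z^*=|Z^*|-3h-\omega.$$
Then $0\le z^*\le|Z^*|=O(\eps^{110}n)$. Take a second template, with parameters $|Z^*|$ and $z^*$. Identify its flexible set with $Z^*$, and its set $Y$ with a set $Y^*$ of newly chosen vertices of $W_1$.

For each slot of this template, with neighbors $v_1,\ldots,v_t$ say, we build a gadget that can pass through any one of the $v_i$. Choose a vertex $u$ so that the colors $\alpha_i=v_i-u$ are admissible. Then choose a vertex $u'$ so that the colors $\alpha_i'=u'-v_i$ are admissible. Thus $\alpha_i+\alpha_i'=d$ for all $i$, where $d=u'-u\ne0$. For each $i<t$, choose $u_i$ so that the four distinct vertices
$$u_i,\qquad u_i+d,\qquad y_i=u_i+\alpha_i,\qquad y_i'=u_i+\alpha_{i+1}$$
are admissible. Then choose $x_i\in T_{y_i+y_i'}$ so that the vertices $x_i$ and $x_i'=y_i+y_i'-x_i$, and the colors $y_i-x_i$ and $y_i'-x_i$, are admissible. For $1\le\ell\le t$, the $\ell$th {\em state} of the gadget consists of the path $u\to v_\ell\to u'$ together with
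$$\begin{array}{lll}
u_i\to y_i\to u_i+d\quad\text{and}&x_i\to y_i'\to x_i'&\text{for }i<\ell,\\[2pt]
u_i\to y_i'\to u_i+d\quad\text{and}&x_i\to y_i\to x_i'&\text{for }\ell\le i<t.
\end{array}$$
In every state these paths have the same ends and use the same set of colors, each once. They also use the same vertices, apart from $v_\ell$. Append the $2t-1$ paths to $\Pi$ one at a time. To reach the first vertex $x$ of the next one, use $v\to y\to x$, where $y\in T_{v+x}$ is chosen so that the vertex $y$ and the colors $y-v$ and $x-y$ are admissible.

(c) Let $c_1,\ldots,c_b$ be the elements of $A\setminus H$, listed in the order in which they occur in an ordering of $A$ whose partial sums meet $m$ cosets. For each $i$ in turn, append an arc of a newly chosen color and then an arc of color $c_i$, so that both new vertices are admissible. Finish with one more arc of a newly chosen color, and call its head $v^*$. Each of the $m$ cosets contains one of these $b+1$ newly colored arcs. In each of $\mu$ of the cosets, {\em mark} one such arc.

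Let $C$ be the set of colors in $A\cap H$ that are not in the pool, not in $R_2$, and not used in this step. Then
\begin{equation}\label{eq:C}
k-|C|=O(\eps^{110}n)=O(\eps^{109}k).
\end{equation}

\medskip\noindent{\em Step 3: many forests.}
Let $s'\in H$ be $s$ minus the representative of its coset, and let $V=H\setminus(W_1\cup W_2\cup\{0,s'\})$. Then $V$ has bias at most $\delta n/2$ and size $n^*=(1-\eps)n+O(\eps^{110}n)$. We shall produce at least
\begin{equation}\label{eq:target}
k!\,\exp\big(-k\,\varphi(k/(mn))-O(\eps^{1/2}k)\big)
\end{equation}
different arc sets $M$. Each will be the arc set of a linear forest with at most $\eta k$ components, which we call {\em strands}. The strands will lie in the marked cosets and avoid $s$, $\widetilde W_2$ and all possible vertices of $\Pi$. The colors of $M$ will be distinct elements of $C$, and at most $\eta k+\mu$ colors of $C$ will be missed.

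In the loose case let $L=\lfloor|C|/\mu\rfloor\ge\eps^3n$. If $\mu=m$ then $L\le k/m\le(1-3\eps)n$, and otherwise $L\le2\eps n$. So $L\le n^*$ and $L/n^*\le k/(mn)+O(\eps)$. Fix $\mu L$ colors of $C$ and partition them into sets $C_1,\ldots,C_\mu$ of size $L$. For each $i$, choose a uniform set $V_i\subseteq V$ of size $L$. Apply Lemma~\ref{lem:forest} with $X=Y=V_i$, color set $C_i$ and $F$ empty. Translate the resulting forest on $V_i$ by the representative of the $i$th marked coset. The number of ways to do all this is at least
$$\frac{(\mu L)!}{L!^\mu}\left[\frac12\binom{n^*}{L}\Big(\frac{L^2}{e^2n}\Big)^Le^{-O(\eta L\log n)}\right]^\mu
\ge(\mu L)!\,\exp\big(-\mu L\,\varphi(L/n^*)-O(\eps k)\big),$$
by (\ref{eq:birthday}) and Stirling's formula. The resulting arc set determines all but $\eta L$ elements of each $V_i$ and each $C_i$, so it arises at most $n^{2\eta k}$ times. With (\ref{eq:C}) and the continuity estimate for $\varphi$, this gives (\ref{eq:target}).

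In the tight case we have to count vertices exactly. Let $\ell$ be the number of arcs that $\Pi$ will have when completed. These use $3h$ of the pool pairs, so
\begin{equation}\label{eq:exact}
k=\ell+2j+|A\cap R_2|+|C|=\ell+1+\omega+|C|.
\end{equation}
The completed $\Pi$ will contain $Y^*$, every other vertex chosen in Step~2 that is not a candidate, and exactly $3h+z^*=|Z^*|-\omega$ vertices of $Z^*$. Hence $Z^*$, the vertex $0$ and the vertices chosen in Step~2 number $\ell+1+\omega=k-|C|$ altogether. As $n\ge k+1$, at least $|C|$ other vertices of $H$ are different from $s$. They include all of $V$. Extend $V$ to a set $V\cup U$ of exactly $|C|$ such vertices, where $U$ is disjoint from $V$. Then $|U|=(1+o(1))\eps n$.

The set $A\setminus(R_1\cup R_2)$ lies in $C$ and has bias at most $\delta n/2$. Choose at random disjoint subsets $C_1,C_2$ of it, and disjoint subsets $V_1,V_2$ of $V$, all of size $|U|$. We may assume that the sets $C_i$, $V_i$ and $V\setminus V_i$ are all uniform. Apply Lemma~\ref{lem:forest} three times, with the tails, heads and colors taken from
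$$(V_1,\,U,\,C_1),\qquad(U,\,V_2,\,C_2),\qquad\big(V\setminus V_1,\ V\setminus V_2,\ C\setminus(C_1\cup C_2)\big),$$
and with $F$ consisting each time of the arcs already found. This gives a linear forest on $V\cup U$. In the third application $L=n-O(\eps n)$, so there are at least $k!\exp(-k-O(\eps k\log k))$ outcomes. Since $m=1$ and $\varphi(k/n)\ge1-O(\eps)$, we again have (\ref{eq:target}).

\medskip\noindent{\em Step 4: joining the strands and using the spare colors.}
Fix one of these forests. We use the following way of walking from $x$ to $y$. Suppose that
$$y-x=\sum_{i=1}^t(g_i+e_i),$$
where $t\ge1$ and each $e_i$ is either $0$ or a color that we wish to use. Choose $g_i$-pairs $\{a_i,b_i\}$ one after another, and take the colors in the order
\begin{equation}\label{eq:weave}
a_1,e_1;\quad a_2,b_1,e_2;\quad a_3,b_2,e_3;\quad\ldots;\quad a_t,b_{t-1},e_t;\quad b_t,
\end{equation}
omitting zeros. The walk ends at $y$. The $i$th group leads to at most three vertices, each of the form $a_i+z$ with $z$ determined by the earlier choices. These vertices are distinct provided that $b_{i-1}\ne-e_i$, which excludes one value of $a_{i-1}$. Each vertex or color that must be avoided excludes at most three values of $a_i$. We always avoid $0$, $s$, and the vertices and colors already used.

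Delete each marked arc, and join its tail to its head by a route that passes through all of the strands in its coset in turn. This requires at most $\eta k+\mu$ connections, each between distinct vertices $x$ and $y$ with $y-x\in H$. If $y-x\in K$, use (H2) to write $y-x$ as a sum of at most $\eps^{-2}$ popular elements $g_i$, and take every $e_i=0$. If $y-x\notin K$, first pick an unused color $e_1\ne y-x$ in $A\cap R_2\cap(H\setminus K)$, a set with at least $\eps^{462}n$ elements, and write $y-x-e_1$ in this way instead. All of the connections together involve $O(\eps^{1398}n)$ vertices and colors. So (P2) lets us realize each by (\ref{eq:weave}), with colors in $A\cap R_2$ and interior vertices in $\widetilde W_2$.

The colors outside the pool that are now unused lie in $H$. There are at most $|R_2|+\eta k+2\mu\le j$ of them, counting those of the marked arcs. List them as $e_1,\ldots,e_j$, padding with zeros. The walk from $0$ to $v^*$ accounts for every other color outside the pool, and for $3h$ gaps that each contribute $g$. The pool has sum $(3h+j)g$. Therefore
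$$s-v^*=\sum_{i=1}^j(g+e_i).$$
Use (\ref{eq:weave}) once more to go from $v^*$ to $s$, this time with every $a_i\in P$ and with interior vertices in $\widetilde W_2$. Only $O(j)=o(\eps^{441}n)$ values are excluded at any stage, so this is possible by (P3).

\medskip\noindent{\em Step 5: completing $\Pi$.}
Exactly $h-j$ flexible pairs remain. The first template matches the $3h$ remaining pool pairs to the gaps left in Step~2(a). Fill each gap with its pair, using one candidate for each.

In the tight case it remains to decide the gadgets. The whole walk has $k$ arcs, and so $k-1$ interior positions. Of these, $\ell$ belong to $\Pi$ and $|C|$ to the strands. By (\ref{eq:exact}), Step~4 used exactly $\omega$ vertices of $W_2$. Thus exactly $|Z^*|-3h-\omega=z^*$ vertices of $Z^*$ are unused. The second template matches these, together with $Y^*$, to the gadgets. Put each gadget in the state that passes through its matched vertex.

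In both cases we now have a walk from $0$ to $s$ that uses each color of $A$ once, and whose interior vertices are distinct and different from $0$ and $s$. It is a sequencing, and it contains $M$. By (\ref{eq:C}), the set $M$ omits only $O(\eps^{109}k)$ of its arcs. So each sequencing arises from at most $k^{O(\eps^{109}k)}$ sets $M$, and the theorem follows from (\ref{eq:target}).
\end{proof}

\section{The number of sequencings}\label{sec:count}

The upper bound combines a sampling argument with the entropy method of Radhakrishnan \cite{R97}, in the form used for Latin transversals by Glebov and Luria \cite{GL16}.

\begin{lem}\label{lem:entropy}
Let $X,Y,C\subseteq G$ be finite sets of equal size. Suppose that $D(y)>0$ and $D(y)\ge|X\cap(y-C)|$ for each $y\in Y$. Then the number of perfect matchings from $X$ to $Y$ whose arcs have distinct colors from $C$ is at most
$$\prod_{y\in Y}D(y)\exp\big(-2+\pi D(y)^{-1/2}\big).$$
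\end{lem}

\begin{proof}
We may assume that there is such a matching. Choose one uniformly at random. Give the elements of $Y$ independent uniform labels in $[0,1]$, and reveal the arcs in decreasing order of the labels of their heads.

Condition on the matching and on the label $u$ of $y$. Consider an arc from $X$ to $y$, with color in $C$, that is not in the matching. Its tail and its color are used by two different arcs of the matching, neither of which enters $y$. It is still a possibility when $y$ is reached only if both of those arcs are unrevealed, and this has probability $u^2$. By the chain rule and Jensen's inequality, the entropy of the matching is at most $\sum_y\int_0^1\log(1+D(y)u^2)\,du$. Finally,
$$\int_0^1\log(1+Du^2)\,du\le\log D-2+\int_0^\infty\log\Big(1+\frac1{Du^2}\Big)\,du=\log D-2+\frac{\pi}{\sqrt D}.\qedhere$$
\end{proof}

\begin{thm}\label{th:upper}
Let $H$ be a finite subgroup with $b=|A\setminus H|\le k/2$, and let $\nu=m_H(A)|H|$. Then
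$$N(A)\le k!\,\exp\big(-k\,\varphi(k/\nu)+O(k^{0.95}+b\log k)\big).$$
\end{thm}

\begin{proof}
If $\nu\ge k^{1.05}$, then $k\varphi(k/\nu)\le k^{0.95}$ and the bound $N(A)\le k!$ suffices. So assume that $\nu<k^{1.05}$. Put $C=A\cap H$ and $k'=k-b$. A sequencing is determined by its set of arcs.

First specify the order in which the elements of $A\setminus H$ occur. This determines the union $\Lambda$ of the cosets visited, and $|\Lambda|\le\nu$. Then specify the tails of the arcs with these $b$ colors. So far there are at most $(k\nu)^b$ possibilities. The other arcs form a perfect matching from a set $X\subseteq\Lambda$ to a set $Y\subseteq\Lambda$, both of size $k'$. The set of all $k$ tails is obtained from the set of all $k$ heads by replacing $s$ with $0$, so $Y$ determines $X$.

Let $\ell=\lceil k^{2/3}\rceil$. Hoeffding's inequality, applied to a random subset, shows that $X$ has an $\ell$-element subset $X_0$ such that
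$$|X\cap(y-C)|\le D(y):=\frac{k'}{\ell}\,|X_0\cap(y-C)|+k^{0.9}\qquad\text{for all }y\in\Lambda.$$
Specify $X_0$ as well, in at most $\nu^\ell$ ways. The function $D$ is now fixed, and
$$\sum_{y\in\Lambda}D(y)\le k^2+\nu k^{0.9}\le k^2(1+k^{-0.05}).$$
By Lemma~\ref{lem:entropy}, the number of sequencings consistent with these data is at most
$$e^{-2k'+\pi k^{0.55}}\sum_{Y\subseteq\Lambda,\ |Y|=k'}\ \prod_{y\in Y}D(y)\le e^{-2k'+O(k^{0.95})}\binom{\nu}{k'}\Big(\frac{k^2}\nu\Big)^{k'}.$$
The second step is Maclaurin's inequality for $\nu$ nonnegative numbers, padding with zeros if necessary. Replacing $k'$ by $k$ costs a factor $e^{O(b\log k)}$, and
$$\binom\nu k\Big(\frac{k^2}{e^2\nu}\Big)^k\le\binom\nu k\frac{k!^2}{\nu^k}=k!\prod_{i=0}^{k-1}(1-i/\nu).$$
The result follows from (\ref{eq:birthday}).
\end{proof}

\begin{proof}[Proof of Theorems~\ref{th:main} and~\ref{th:count}]
We first show that, with $c=10^{-12}$,
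\begin{equation}\label{eq:lower}
N(A)\ge k!\,\exp\big(-k\,\varphi(k/\nu(A))-k^{1-c}\big).
\end{equation}
Let $\eps=k^{-10^{-6}}$. Write $\langle A\rangle=\Z^d\times T$ with $T$ finite, and reduce the factor $\Z^d$ modulo a prime $q>k^2$. For large $q$ this map is injective on $A\cup\{0\}$ and sends no element of $A\setminus T$ into $T$. A sequencing of the image of $A$ lifts to a sequencing of $A$. So if the image is scattered, then (\ref{eq:lower}) follows from Theorem~\ref{th:scattered}.

Otherwise Theorem~\ref{th:structure} gives a subgroup $H$ of order $n\le k/\eps<q$. Such a subgroup lies in $T$, so (H1) and (H2) hold in $G$ itself, and (\ref{eq:eps}) holds too. Let $m=m_H(A)$. By (H1), $H$ is one of the subgroups in the definition of $\nu(A)$, and hence $\varphi(k/(mn))\le\varphi(k/\nu(A))$. If $k\le(1-3\eps)mn$, the loose case of Theorem~\ref{th:dense} gives (\ref{eq:lower}).

If $k>(1-3\eps)mn$, then $m=1$ because $k\le(1+\eps)n$. So $A\subseteq H$ and $n-k<3\eps n$. Each nonzero $g\in H$ has at most $n/2$ solutions to $2a=g$, and therefore has at least $n/5$ $g$-pairs. Thus (H1) and (H2), with $K=H$, also hold for the parameter $\eps'=(30\eps)^{1/30000}$, which satisfies (\ref{eq:eps}). With this parameter we are in the tight case of Theorem~\ref{th:dense}, and again (\ref{eq:lower}) follows.

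Since $\varphi\le1$, the bound (\ref{eq:lower}) implies Theorem~\ref{th:main}. It is also the lower bound in Theorem~\ref{th:count}. The upper bound there is trivial if $\nu(A)=\infty$, and otherwise it is Theorem~\ref{th:upper} for a subgroup attaining $\nu(A)$. In $\Z_p$ that subgroup is the whole group, and $b=0$.
\end{proof}

For the corollary it remains to deal with bounded $k$. We repeat the short argument of Kravitz \cite{K24} and Sawin \cite{S15}, keeping track of $s_0$.

\begin{proof}[Proof of Corollary~\ref{cor:primes}]
Let every prime factor of $n$ exceed $k_0^{k_0}$, and let $1\le k<k_0$. By the pigeonhole principle there is an integer $u$ with $1\le u\le k^k$ such that every element of $uA$ is represented by an integer of absolute value less than $n/k$. The multiplier $u$ is a unit, and a sum of distinct representatives vanishes modulo $n$ only if it vanishes in $\Z$. So it suffices to sequence a set $P\cup(-P')$, where $P$ and $P'$ are finite sets of positive integers.

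We claim that $P$ and $P'$ can be ordered so that no nonempty initial segment of one has the same sum as an initial segment of the other, except possibly when both segments are the whole sets. By symmetry, assume that the total of $P$ is at least that of $P'$. If $|P|\le1$, any orderings will do. Otherwise put last an element of $P$ whose removal leaves the two totals unequal, and order the rest by induction. This proves the claim.

Now list $P$ in reverse order, followed by $-P'$. A zero-sum block must consist of an initial segment of $P$ and the negative of an initial segment of $P'$, and so it is the whole list.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

Together with \cite{CDFV26}, Theorem~\ref{th:main} leaves Alspach's Conjecture open only for $20<k<k_0$. We have not closed this gap. Our $k_0$ is far too large for a computer search, and we have not tried to optimize it. The proofs depend on concentration inequalities throughout, so the remaining values of $k$ are likely to need a different idea.

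One may also ask for the lower order terms in Theorem~\ref{th:count}. For example, is $N(A)$ within a factor $k^{O(1)}$ of $k!\prod_{i<k}(1-i/p)$ whenever $A\subseteq\Z_p\setminus\{0\}$ has at least $p/2$ elements?

Finally, we used commutativity in the repair of Section~\ref{sec:prob} and in the reordering (\ref{eq:weave}). In view of \cite{KW26b}, it is natural to ask whether a lower bound of $k!\,e^{-k-o(k)}$ holds in nonabelian groups.

\end{document}
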